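\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{examp}[theo]{Example}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{0}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title{On pairings with prescribed differences and the functional batch property of the simplex code}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Balister, Gy\H{o}ri and Schelp conjectured that any $2^{r-1}$ nonzero vectors in $\F_2^r$ with sum zero are the differences of a partition of $\F_2^r$ into pairs. Zhang, Etzion and Yaakobi conjectured that the binary simplex code of dimension $r$ can serve any $2^{r-1}$ requests for linear combinations from disjoint sets of positions. We prove both conjectures for all $r\geq2$.

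First we attach a check to each nonzero vector, by a fixed rule reminiscent of the generic erasure correcting sets of Hollmann and Tolhuizen. After a change of basis, the graph that records how these checks interact can be taken apart two vertices at a time. We use this to find the exact power of two dividing a signed count of the partitions, which therefore is not zero. Then we determine the minimum length of a functional batch code for every multiple of $2^{r-1}$ requests, and we prove Bacher's seating conjecture for odd prime powers. We end with some open questions.
\end{abstract}

\section{Introduction}

This paper concerns the following way of reading data in parallel. There are $r$ information bits, and each of a number of servers stores one linear combination of them. Several users each request a linear combination. A user is served by a set of servers whose stored bits add up to the requested one, and no server may be used twice. If every sequence of $t$ requests can be served, we have a \emph{functional $t$-batch code}. Zhang, Etzion and Yaakobi \cite{ZEY} introduced this notion as an extension of the batch codes of \cite{IKOS}, where only information bits are requested.

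The natural candidate is the simplex code, in which each of the $2^r-1$ nonzero combinations is stored once. Its generator matrix is the parity check matrix of the Hamming code. It cannot serve more than $2^{r-1}$ requests, and it is conjectured in \cite{ZEY} that it can always serve this many. To reach this number, nearly every request must be served by just two servers. This leads to an older conjecture of Balister, Gy\H{o}ri and Schelp \cite{BGS}: if $r\geq2$ and $\bd_1,\ldots,\bd_{2^{r-1}}$ are nonzero vectors in $\F_2^r$ with sum zero, then $\F_2^r$ can be split into pairs such that the $i$-th pair has difference $\bd_i$.

To our knowledge only special cases have been settled. The pairing conjecture is proved for $r\leq5$ in \cite{BGS}. Golowich and Kim \cite{GK} and Kov\'acs \cite{Ko} treat sequences with few distinct values. Kov\'acs also treats, for large $r$, sequences in which a fraction $1/2+\varepsilon$ of the vectors are equal, and he discusses approximate versions. On the coding side, Wang, Kiah, Cassuto and Bruck \cite{WKCB} showed that $2^{r-1}$ requests for information bits can be served. Hollmann, Khathuria, Riet and Skachek \cite{HKRS} extended this to requests that all lie outside one hyperplane, a case that is governed by a theorem of Hall \cite{Ha}. For arbitrary requests, Yohananov and Yaakobi \cite{YY} served $\lfloor\frac56 2^{r-1}\rfloor-r$ of them.

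We prove both conjectures in full. Our choice of checks resembles a construction of Hollmann and Tolhuizen \cite{HT}, who studied iterative erasure decoding. Rather than choosing parity checks for each code separately, they fix one ``generic'' list in advance. The list is determined only up to a change of basis, and it allows the erasures to be removed one after another. Their basic example is the set of vectors that start with a one, which is the complement of a hyperplane. We cut the nonzero vectors into nested copies of that set, and use as the check for a vector the position of its first one. Again a change of basis and an iterative removal do the work, although here the objects removed are vertices of a graph. No theorem from \cite{HT} is needed.

Section~\ref{S:not} fixes the terminology. In Section~\ref{S:graph} we choose a basis in which each check is used an even number of times, and we show that the resulting \emph{check graph} can be peeled two vertices at a time. We deduce that a certain average of signs attached to this graph is a $2$-adic unit.

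In Section~\ref{S:det} we write a signed count of the pairings as a coefficient of a determinant, and expand it over set partitions. One term turns out to contain fewer factors two than all the others. This proves the pairing conjecture, with at least $2^{2^{r-1}-1}$ solutions for each sequence (Theorem~\ref{main}). Isolating one term of least valuation in such an expansion is an idea that Thomas \cite{Th} used for circulant determinants of prime power order. His matrices commute. Ours do not, and the check graph is what controls the signs that result.

Section~\ref{S:batch} gives the consequences for batch codes. In Section~\ref{S:odd} we apply the same expansion to Bacher's conjecture on pairings modulo an odd number (see \cite{PM,KP}). This is known for primes \cite{PM,KP}, and its analogue for even moduli was proved in \cite{KS}. We prove it for all odd prime powers. Section~\ref{S:end} lists some questions that remain.

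\section{Notations and definitions}\label{S:not}

Binary vectors are written in boldface, and $\bx\cdot\by$ is their inner product in $\F_2$. In Sections~\ref{S:not}--\ref{S:batch} we assume that $r\geq2$, and we put $m=2^{r-1}$.

For a rational number $x$, we write $v(x)$ for the exponent of $2$ in $x$, with $v(0)=\infty$. If $s(k)$ is the number of ones in the binary expansion of $k$, then by Legendre's formula
\begin{equation}\label{legendre}
v(k!)=k-s(k).
\end{equation}
In particular $v(k!)\leq k-1$ for $k\geq1$, and $v(m!)=m-1$.

\begin{defi}
Let $D=(\bd_1,\ldots,\bd_m)$ be a sequence in $\F_2^r$. A \emph{pairing} for $D$ is a sequence $(P_1,\ldots,P_m)$ of sets of size two that partition $\F_2^r$, such that the two elements of $P_i$ add up to $\bd_i$. We call $D$ \emph{admissible} if all $\bd_i$ are nonzero and $\sum_i\bd_i=\bz$.
\end{defi}

The vectors of $\F_2^r$ add up to $\bz$, so only admissible sequences can have a pairing.

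\begin{defi}
The \emph{level} of a nonzero vector is the position of its first one. A sequence of nonzero vectors is \emph{balanced} if each level occurs an even number of times and the levels are in nondecreasing order.
\end{defi}

The vectors of level $1$ form the set called $\mathcal{A}_{r,r}$ in \cite{HT}. Those of level $a$ form a copy of $\mathcal{A}_{r-a+1,r-a+1}$, preceded by $a-1$ zeroes.

\begin{defi}\label{checkgraph}
Let $D$ be a balanced sequence of length $k$, in which $\bd_i$ has level $a_i$. Its \emph{check graph} $\Gamma(D)$ has the vertices $1,\ldots,k$. Vertices $i<j$ are adjacent if $a_i<a_j$ and $\bd_i$ has a one in position $a_j$.
\end{defi}

\begin{examp}
For $r=4$, the table shows a balanced admissible sequence and a pairing for it.
\begin{center}
\begin{tabular}{cccc}
$i$ & $\bd_i$ & level & $P_i$\\ \hline
1 & 1000 & 1 & 0000, 1000\\
2 & 1011 & 1 & 0111, 1100\\
3 & 0100 & 2 & 0001, 0101\\
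4 & 0110 & 2 & 1001, 1111\\
5 & 0010 & 3 & 0100, 0110\\
6 & 0011 & 3 & 1101, 1110\\
7 & 0001 & 4 & 0010, 0011\\
8 & 0001 & 4 & 1010, 1011
\end{tabular}
\end{center}
Since $\bd_5+\bd_6+\bd_7=\bz$, every hyperplane contains one of the vectors. In the check graph, $2$ is joined to $5,6,7,8$, vertex $4$ is joined to $5,6$, and vertex $6$ is joined to $7,8$.
\end{examp}

The vertices of our graphs are always integers. The next definition describes one step of the removal process, and the process as a whole.

\begin{defi}
A graph is \emph{reducible} if its two largest vertices are not adjacent and have the same neighbours. The graph without vertices is \emph{peelable}. Any other graph is \emph{peelable} if it is reducible and deleting its two largest vertices leaves a peelable graph.
\end{defi}

\begin{defi}
Let $\Gamma$ be a graph with $k$ vertices. An ordering $\sigma$ of the vertices \emph{inverts} the edge $\{i,j\}$, where $i<j$, if it puts $j$ before $i$. Let $\mathrm{inv}(\sigma)$ be the number of inverted edges. We define
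\[ \varphi(\Gamma)=\frac1{k!}\sum_\sigma(-1)^{\mathrm{inv}(\sigma)} . \]
\end{defi}

For instance, $\varphi=1$ for a graph without edges, $\varphi=0$ for a single edge, and $\varphi=1/3$ for the path with edges $\{1,2\}$ and $\{1,3\}$.

\section{Balanced sequences and their check graphs}\label{S:graph}

Reordering a sequence does not change its number of pairings, and neither does applying an invertible linear map to all its vectors. We call sequences \emph{equivalent} if they are related by these two operations.

\begin{prop}\label{balance}
Every sequence of an even number of nonzero binary vectors of the same length is equivalent to a balanced sequence.
\end{prop}
\begin{proof}
We use induction on the length $n$ of the vectors. If $n=1$, all vectors have level $1$ and we are done.

Let $n\geq2$. The sum of the sequence lies in some hyperplane, and after a change of basis this is the hyperplane $x_1=0$. The number of vectors of level $1$ is then even. So the other vectors, all of which start with a zero, are even in number as well. By induction, an invertible map on the last $n-1$ coordinates makes each level occur an even number of times among them. This map leaves the first coordinate alone, so the vectors of level $1$ keep their level. It remains to sort the sequence by level.
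\end{proof}

For a balanced sequence, the removal process never gets stuck.

\begin{prop}\label{peel}
The check graph of a balanced sequence is peelable.
\end{prop}
\begin{proof}
If the sequence is not empty, its last two vectors have the same level $a$. The corresponding vertices are therefore not adjacent. A vertex $i$ is adjacent to either of them precisely when $a_i<a$ and $\bd_i$ has a one in position $a$. So the graph is reducible. Deleting the two vertices leaves the check graph of a shorter balanced sequence, and we can use induction.
\end{proof}

We now show that peeling preserves $\varphi$ modulo two.

\begin{lem}\label{twins}
\emph{(i)} Every graph $\Gamma$ satisfies $v(\varphi(\Gamma))\geq0$.

\noindent
\emph{(ii)} If $\Gamma$ is reducible and $\Gamma'$ is obtained by deleting its two largest vertices, then $v(\varphi(\Gamma)-\varphi(\Gamma'))\geq1$.
\end{lem}
\begin{proof}
Choose an ordering uniformly at random. For an edge $e$, let $I_e$ be $1$ if $e$ is inverted and $0$ otherwise. Then $\varphi(\Gamma)$ is the expectation of $\prod_e(1-2I_e)$. Expanding the product gives
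\begin{equation}\label{expand}
\varphi(\Gamma)=\sum_F \omega(F),\qquad \omega(F)=(-2)^{|F|}\Pr[\text{all edges in $F$ are inverted}],
\end{equation}
where $F$ runs over all sets of edges, and $\omega(\emptyset)=1$.

The orderings induced on disjoint sets of vertices are independent. Hence $\omega(F)$ is the product of the numbers $\omega(C)$ over the connected components $C$ of $F$. Suppose that such a component has $h$ vertices, and that $N(C)$ of the $h!$ orderings of these vertices invert all its edges. Then $\omega(C)=(-2)^{|C|}N(C)/h!$. As $C$ is connected, we have $|C|\geq h-1\geq v(h!)$, and so
\begin{equation}\label{comp}
v(\omega(C))\geq v(N(C))\geq0 .
\end{equation}
Thus $v(\omega(F))\geq0$ for every $F$, which proves (i).

For (ii), let $\tau$ interchange the two largest vertices $u$ and $u'$. It maps edges to edges. An edge at $u$ or $u'$ has its other end smaller than both, so $\tau$ also maps the smaller end of each edge to the smaller end of its image. Consequently $\omega(\tau F)=\omega(F)$. We split the sum (\ref{expand}) into three parts.

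(a): The sets $F$ with $\tau F\neq F$. These come in pairs, and each pair contributes $2\omega(F)$, which has valuation at least $1$.

(b): The sets $F$ with $\tau F=F$ that have an edge at $u$ or $u'$. Here $u$ and $u'$ have a common neighbour in $F$. So they lie in one component $C$, and $\tau C=C$. Interchanging $u$ and $u'$ is an involution without fixed points on the orderings counted by $N(C)$. Hence $N(C)$ is even, and $v(\omega(F))\geq1$ by (\ref{comp}).

(c): The sets $F$ with no edge at $u$ or $u'$. These are the sets of edges of $\Gamma'$, and together they contribute $\varphi(\Gamma')$.
\end{proof}

\begin{cor}\label{unit}
If $D$ is balanced, then $v(\varphi(\Gamma(D)))=0$.
\end{cor}
\begin{proof}
By Proposition~\ref{peel} and repeated use of Lemma~\ref{twins}(ii), we have $v(\varphi(\Gamma(D))-1)\geq1$.
\end{proof}

\section{A determinant for the pairings of a balanced sequence}\label{S:det}

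For complex $n\times n$ matrices $M_1,\ldots,M_n$, let $\Delta(M_1,\ldots,M_n)$ be the coefficient of $t_1t_2\cdots t_n$ in $\det(t_1M_1+\cdots+t_nM_n)$. We begin with a classical expansion of this coefficient.

\begin{lem}\label{traces}
For a set $B\subseteq\{1,\ldots,n\}$ of size $k\geq1$, put
\[ T(B)=\frac{(-1)^{k-1}}{k}\sum_{(i_1,\ldots,i_k)}\tr(M_{i_1}\cdots M_{i_k}), \]
where the sum is over all orderings of $B$. Then
\[ \Delta(M_1,\ldots,M_n)=\sum_{\mathcal P}\prod_{B\in\mathcal P}T(B), \]
where $\mathcal P$ runs over the partitions of $\{1,\ldots,n\}$ into nonempty blocks.
\end{lem}
\begin{proof}
Consider the sum
\[ \sum_{x_1,\ldots,x_n}\ \sum_{\pi\in S_n}\sgn(\pi)\prod_{i=1}^nM_i(x_i,x_{\pi(i)}), \]
in which each $x_i$ runs over the row indices. The inner sum is the determinant of the matrix with $(i,j)$ entry $M_i(x_i,x_j)$. If two of the $x_j$ coincide, this matrix has two equal columns. Otherwise, its determinant is that of the matrix whose row $x_i$ is taken from $M_i$, for each $i$. Since the determinant is linear in each row, the total is $\Delta(M_1,\ldots,M_n)$.

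Now fix $\pi$ and sum over the $x_i$ first. The result is a product over the cycles of $\pi$, in which the cycle $(i_1,\ldots,i_k)$ contributes $(-1)^{k-1}\tr(M_{i_1}\cdots M_{i_k})$. Each cycle on a set $B$ arises from $k$ orderings of $B$, and these give the same trace. Grouping the permutations by the partition into cycles gives the formula.
\end{proof}

Next we choose the matrices. Let $W=\F_2^{r-1}$, with coordinates numbered $2,\ldots,r$. Thus $|W|=m$ and $\F_2^r=\F_2\times W$. For $\bc,\bw\in W$, let $M_{\bc,\bw}$ be the real matrix with rows and columns indexed by $W$ and with entries
\[ M_{\bc,\bw}(\bx,\by)=\begin{cases}(-1)^{\bc\cdot\bx}&\text{if }\by=\bx+\bw,\\ 0&\text{otherwise.}\end{cases} \]
These are the real Pauli matrices. It follows directly from the definition that
\begin{equation}\label{rules}
M_{\bc,\bw}M_{\bc',\bw'}=(-1)^{\bc'\cdot\bw}M_{\bc+\bc',\bw+\bw'},\qquad
M_{\bc,\bw}^\top=(-1)^{\bc\cdot\bw}M_{\bc,\bw}.
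\end{equation}
Moreover, $M_{\bc,\bw}$ has trace $m$ if $\bc=\bw=\bz$, and trace $0$ otherwise.

From here up to Theorem~\ref{main}, $D=(\bd_1,\ldots,\bd_m)$ is a balanced admissible sequence, in which $\bd_i$ has level $a_i$. Write $\bd_i=(\epsilon_i,\bw_i)$ with $\epsilon_i\in\F_2$ and $\bw_i\in W$. Let $\bc_i=\bz$ if $a_i=1$, and let $\bc_i$ be the unit vector with its one in position $a_i$ if $a_i\geq2$. We put
\[ M_i=M_{\bc_i,\bw_i},\qquad \Delta=\Delta(M_1,\ldots,M_m). \]

\begin{lem}\label{pauli}
\emph{(i)} The matrix $M_i$ is symmetric if $\epsilon_i=1$, and skew-symmetric if $\epsilon_i=0$.

\noindent
\emph{(ii)} If $i$ and $j$ are adjacent in $\Gamma(D)$, then $M_iM_j=-M_jM_i$. Otherwise $M_iM_j=M_jM_i$.

\noindent
\emph{(iii)} We have $M_1M_2\cdots M_m=\pm I$.
\end{lem}
\begin{proof}
If $\epsilon_i=1$, then $\bc_i=\bz$. If $\epsilon_i=0$, then $a_i\geq2$ and $\bc_i\cdot\bw_i=1$. So (i) follows from (\ref{rules}).

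Let $i<j$. By (\ref{rules}), the two matrices commute if $\bc_j\cdot\bw_i+\bc_i\cdot\bw_j=0$, and they anticommute otherwise. If $a_i=a_j$, the two inner products are equal. If $a_i<a_j$, then $\bc_i\cdot\bw_j=0$, while $\bc_j\cdot\bw_i$ is the entry of $\bd_i$ in position $a_j$. Comparing with Definition~\ref{checkgraph} gives (ii).

Finally, $\sum_i\bw_i=\bz$ because $D$ is admissible, and $\sum_i\bc_i=\bz$ because each level occurs an even number of times. So (iii) follows from (\ref{rules}).
\end{proof}

Part (i) of the lemma makes the unwanted terms of the determinant cancel.

\begin{prop}\label{count}
The sequence $D$ has at least $|\Delta|$ pairings.
\end{prop}
\begin{proof}
By the definition of the determinant,
\[ \Delta=\sum_{\pi,\lambda}\sgn(\pi)\prod_{\bx\in W}M_{\lambda(\bx)}(\bx,\pi(\bx)), \]
where $\pi$ is a permutation of $W$ and $\lambda$ is a bijection from $W$ to $\{1,\ldots,m\}$. A term is nonzero precisely when $\pi(\bx)=\bx+\bw_{\lambda(\bx)}$ for all $\bx$, and then it is $\pm1$. We view such a term as a set of disjoint directed cycles covering $W$, in which the arc from $\bx$ to $\pi(\bx)$ has the label $\lambda(\bx)$. Each label occurs once.

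Call a cycle \emph{bad} if an odd number of its labels $i$ have $\epsilon_i=0$. Suppose that we reverse a bad cycle, keeping each label on its arc. This does not change $\sgn(\pi)$, so by Lemma~\ref{pauli}(i) it multiplies the term by $-1$. Among the bad cycles of a term, reverse the one containing the smallest label. This is a sign-reversing involution on the terms that have a bad cycle. Hence at least $|\Delta|$ nonzero terms have no bad cycle.

We turn each of these terms into a pairing. Fix a total order on $W$. Consider a cycle $\bx_0,\bx_1,\ldots,\bx_k=\bx_0$ of the term, where $\bx_0$ is its smallest vertex, and let $i_j$ be the label on the arc from $\bx_{j-1}$ to $\bx_j$. Define $b_0,\ldots,b_k\in\F_2$ by $b_0=0$ and $b_j=b_{j-1}+\epsilon_{i_j}+1$. As the cycle is not bad, $b_k=0=b_0$. Put
\[ P_{i_j}=\{(b_{j-1},\bx_{j-1}),\ (b_j+1,\bx_j)\}\qquad(1\leq j\leq k). \]
The two elements of $P_{i_j}$ add up to $(\epsilon_{i_j},\bw_{i_j})=\bd_{i_j}$. At each vertex $\bx_j$ of the cycle, the incoming arc uses $(b_j+1,\bx_j)$ and the outgoing arc uses $(b_j,\bx_j)$. So when this is done for all cycles, each vector of $\F_2^r$ is used exactly once, and we have a pairing for $D$.

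Different terms give different pairings. Indeed, dropping the first coordinate from the pairs gives back the labelled cycles, apart from their directions. The direction of a cycle is also determined, since the arc leaving its smallest vertex $\bx_0$ has the label of the pair containing $(0,\bx_0)$.
\end{proof}

Parts (ii) and (iii) of Lemma~\ref{pauli} show that $\Delta$ is not zero.

\begin{prop}\label{value}
We have $v(\Delta)=m-1$.
\end{prop}
\begin{proof}
We apply Lemma~\ref{traces}. Let $B\subseteq\{1,\ldots,m\}$ have size $k\geq1$. Write $M_B$ for the product of the $M_i$ with $i\in B$ in increasing order, and $\Gamma_B$ for the subgraph of $\Gamma(D)$ induced on $B$. By Lemma~\ref{pauli}(ii), the product of these matrices in the order $\sigma$ equals $(-1)^{\mathrm{inv}(\sigma)}M_B$. Therefore
\begin{equation}\label{block}
T(B)=(-1)^{k-1}(k-1)!\,\varphi(\Gamma_B)\,\tr(M_B).
\end{equation}
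By (\ref{rules}), the trace of $M_B$ is $0$ or $\pm m$. We distinguish two cases.

(i): $k=m$. Here $\tr(M_B)=\pm m$ by Lemma~\ref{pauli}(iii), and $v(\varphi(\Gamma_B))=0$ by Corollary~\ref{unit}. So $v(T(B))=v(m!)=m-1$.

(ii): $k<m$. Now $k-1<2^{r-1}-1$, so $s(k-1)\leq r-2$. By (\ref{block}), Lemma~\ref{twins}(i) and (\ref{legendre}),
\[ v(T(B))\geq (k-1)-s(k-1)+(r-1)\geq k. \]

The sizes of the blocks of a partition add up to $m$. So by (ii), each partition with at least two blocks contributes a term of valuation at least $m$ to $\Delta$. By (i), the partition with one block contributes a term of valuation $m-1$. The sum therefore has valuation $m-1$.
\end{proof}

We can now prove the conjecture of Balister, Gy\H{o}ri and Schelp.

\begin{theo}\label{main}
Let $r\geq2$ and $m=2^{r-1}$. Let $\bd_1,\ldots,\bd_m$ be nonzero vectors in $\F_2^r$ with sum zero. Then $\F_2^r$ can be partitioned into pairs $P_1,\ldots,P_m$ such that the two elements of $P_i$ add up to $\bd_i$ for every $i$. There are at least $2^{m-1}$ such sequences $(P_1,\ldots,P_m)$.
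\end{theo}
\begin{proof}
Since $m$ is even, Proposition~\ref{balance} shows that the sequence is equivalent to a balanced one. The new sequence is again admissible, and it has the same number of pairings. For it, the integer $\Delta$ is an odd multiple of $2^{m-1}$ by Proposition~\ref{value}. Now apply Proposition~\ref{count}.
\end{proof}

The theorem also settles the problem for shorter sequences.

\begin{cor}
Let $\bd_1,\ldots,\bd_t$ be nonzero vectors in $\F_2^r$. If $t\leq m-2$, there are $t$ disjoint pairs in $\F_2^r$ with these differences. If $t=m-1$, such pairs exist if and only if $\sum_i\bd_i\neq\bz$.
\end{cor}
\begin{proof}
Let $\bs=\sum_i\bd_i$. First let $t=m-1$. If $\bs\neq\bz$, append $\bs$ to the sequence and apply Theorem~\ref{main}. Conversely, if the pairs exist, then the two unused vectors add up to $\bs$, so $\bs\neq\bz$.

If $t\leq m-2$, we may assume that $t=m-2$, after adding arbitrary nonzero vectors. Choose $\bd\notin\{\bz,\bs\}$, append $\bd$ and $\bd+\bs$, and apply Theorem~\ref{main}.
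\end{proof}

\section{Optimal functional batch codes}\label{S:batch}

A binary $r\times n$ matrix is a \emph{functional $t$-batch code} of length $n$ if the following holds. For all nonzero \emph{requests} $\bq_1,\ldots,\bq_t\in\F_2^r$ there are disjoint \emph{recovery sets} $R_1,\ldots,R_t$ of column positions, such that the columns in $R_i$ add up to $\bq_i$. Let $FB(r,t)$ be the minimum length of such a code. For the simplex code, we identify the positions with the nonzero vectors of $\F_2^r$.

The next theorem is the conjecture of Zhang, Etzion and Yaakobi. The passage from pairings to recovery sets by a translation is known (compare \cite{HKRS,YY}); we include it for completeness.

\begin{theo}\label{batch}
The binary simplex code of dimension $r$ is a functional $2^{r-1}$-batch code. All recovery sets can be taken of size at most two.
\end{theo}
\begin{proof}
Let $\bq_1,\ldots,\bq_m$ be the requests, and let $\bs$ be their sum. If $\bs=\bz$, take a pairing for the requests and put $R_i=P_i\setminus\{\bz\}$.

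Suppose that $\bs\neq\bz$. The requests are not all equal to $\bs$, for then their sum would be zero, as $m$ is even. So we may assume that $\bq_1\neq\bs$. The sequence $(\bq_1+\bs,\bq_2,\ldots,\bq_m)$ is admissible, and by Theorem~\ref{main} it has a pairing. Adding one vector to all elements of all pairs gives another pairing, so we can arrange that $P_1=\{\bq_1,\bs\}$. Now take $R_1=\{\bq_1\}$, and $R_i=P_i\setminus\{\bz\}$ for $i\geq2$.
\end{proof}

For even $h$, the following result is a consequence of \cite{YY}. Theorem~\ref{batch} supplies the odd values.

\begin{cor}
For all $h\geq1$ we have $FB(r,h2^{r-1})=h(2^r-1)$.
\end{cor}
\begin{proof}
The upper bound is obtained from $h$ copies of the simplex code. The lower bound is the usual averaging argument. Consider a functional $t$-batch code of length $n$, and let $\bx\neq\bz$. Choose $\bq$ with $\bx\cdot\bq=1$, and request it $t$ times. Each recovery set contains a column whose inner product with $\bx$ is $1$, so there are at least $t$ such columns. A given column has inner product $1$ with at most $2^{r-1}$ vectors $\bx$. Summing over $\bx$ gives $n2^{r-1}\geq t(2^r-1)$.
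\end{proof}

\section{Pairings modulo an odd prime power}\label{S:odd}

Bacher's conjecture states that if $q$ is odd, then any $(q-1)/2$ units of $\Z_q=\Z/q\Z$ are the differences of a partition of $\Z_q\setminus\{0\}$ into pairs. For prime powers this also follows from Lemma~\ref{traces}. Here the matrices commute, so no peeling is needed. We write $v_p$ for the $p$-adic valuation.

\begin{theo}\label{odd}
Let $q=p^e$ with $p$ an odd prime, and let $n=(q-1)/2$. Let $d_1,\ldots,d_n$ be positive integers not divisible by $p$. Then $\Z_q\setminus\{0\}$ can be partitioned into pairs $\{x_i,x_i+d_i\}$, where $1\leq i\leq n$.
\end{theo}
\begin{proof}
Let $R$ be the matrix of the cyclic shift on $\Z_q$, and consider the skew-symmetric matrix
\[ A=\sum_{i=1}^n t_i(R^{d_i}-R^{-d_i}). \]
Let $A'$ be obtained from $A$ by deleting the row and the column indexed by $0$. The coefficient of $t_1\cdots t_n$ in the Pfaffian $\Pf(A')$ is a signed count of the required partitions. We show that it is not zero.

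Let $\zeta$ be a primitive complex $q$-th root of unity. The eigenvalues of $A$ are $\mu_j=\sum_i t_i(\zeta^{jd_i}-\zeta^{-jd_i})$ for $j\in\Z_q$. They satisfy $\mu_0=0$ and $\mu_{-j}=-\mu_j$. As $A$ is circulant, its $q$ principal minors of order $q-1$ are equal, and their sum is $\prod_{j\neq0}\mu_j$. Hence
\[ q\,\Pf(A')^2=(-1)^n(\mu_1\cdots\mu_n)^2, \]
and so $\Pf(A')$ is a nonzero constant times $\mu_1\cdots\mu_n$.

Put $f_i(z)=z^{d_i-1}+z^{d_i-3}+\cdots+z^{1-d_i}$, so that $\mu_j=(\zeta^j-\zeta^{-j})\sum_it_if_i(\zeta^j)$. Let $N_i$ be the diagonal matrix with entries $f_i(\zeta),\ldots,f_i(\zeta^n)$. It suffices to show that $U=\Delta(N_1,\ldots,N_n)$ is not zero.

For a set $B$ of indices, write $f_B=\prod_{i\in B}f_i$ and $d_B=f_B(1)=\prod_{i\in B}d_i$. The sum of $f_B$ over all $q$-th roots of unity is $qg_B$ for some integer $g_B$. Since $f_B(z)=f_B(z^{-1})$, the numbers in Lemma~\ref{traces} are now
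\[ T(B)=(-1)^{|B|-1}(|B|-1)!\,\Bigl(\frac{qg_B}{2}-\frac{d_B}{2}\Bigr). \]

We expand the products in that lemma. Fix the blocks $B_1,\ldots,B_h$ for which the first of the two terms is chosen. Let them have sizes $k_1,\ldots,k_h$, and let $J$ be the set of the $j$ remaining indices. Summing over all partitions of $J$ gives the factor
\[ d_J\sum_{\pi\in S_j}\sgn(\pi)\bigl(-\tfrac12\bigr)^{\mathrm{cyc}(\pi)}
=d_J\,j!\binom{-1/2}{j}=d_J\,j!\,\bigl(-\tfrac14\bigr)^j\binom{2j}{j}, \]
where $\mathrm{cyc}(\pi)$ is the number of cycles of $\pi$. We distinguish two cases.

(i): $h=0$. Then $j=n$. Modulo $p$ we have $(1+z)^{q-1}=(1+z^q)/(1+z)$, so $\binom{2n}{n}\equiv\pm1$. As $p$ does not divide $d_J$, this contribution has $p$-adic valuation exactly $v_p(n!)$.

(ii): $h\geq1$. The contribution has $p$-adic valuation at least
\begin{equation}\label{oddval}
v_p(j!)+\sum_{l=1}^h\bigl(v_p((k_l-1)!)+e\bigr).
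\end{equation}
For integers $a\geq0$ and $k\geq1$ with $a+k\leq n$, the number
\[ \frac{a!\,(k-1)!}{(a+k)!}=\int_0^1z^{k-1}(1-z)^a\,dz=\sum_{i=0}^a\binom ai\frac{(-1)^i}{k+i} \]
has $p$-adic valuation at least $1-e$, because all denominators are less than $q$. In other words,
\[ v_p(a!)+v_p((k-1)!)+e\geq v_p((a+k)!)+1. \]
Using this $h$ times, we find that (\ref{oddval}) is at least $v_p(n!)+h$.

It follows that $v_p(U)=v_p(n!)$, and hence $U\neq0$.
\end{proof}

\section{Concluding remarks}\label{S:end}

We have shown that every admissible sequence in $\F_2^r$ has a pairing, and hence that the simplex code is an optimal functional batch code. The basis in Proposition~\ref{balance} is easy to compute, but the rest of the proof only shows that a pairing exists. When all vectors lie outside a hyperplane, the exchange argument of \cite{Ha,HKRS} finds one efficiently. We do not know an algorithm for the general case that runs in time polynomial in $2^r$. Such an algorithm would be needed to serve requests in practice.

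The bound $2^{m-1}$ in Theorem~\ref{main} is attained for $r=2$. It is also attained for $r=3$, by the sequences $(\bx,\bx,\by,\by)$ with $\bx\neq\by$. We expect the minimum number of pairings to be much larger when $r$ is large.

Finally, the proof of Theorem~\ref{odd} uses one prime only. It does not cover moduli with two different prime factors, and for these we leave Bacher's conjecture open.

\end{document}
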